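\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\tb}{\mathbb{T}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\yy}{\mathcal{Y}}
\newcommand{\hl}{\widehat{L}}

\begin{document}

\title[Rational homology spheres in $\cc\pp^3$]{Open Gromov-Witten Theory of Lagrangian Rational Homology Spheres in $\cc\pp^{3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define equivariant open Gromov-Witten invariants for an arbitrary Lagrangian rational homology sphere $L\subset\cc\pp^3$. They are determined by three disc counts, and we show that these counts satisfy a congruence modulo $p^2$ for every prime $p\geq5$. The congruences force an elliptic curve attached to $L$ to have complex multiplication.

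We deduce that the number of Maslov index two discs through a point of $L$ is $0$ or $\pm3$, that the invariants of $L$ are proportional to those of $\rr\pp^3$ or of the Chiang Lagrangian, and that the exponent of $H_1(L;\zz)$ is bounded. In particular, only finitely many lens spaces are Lagrangian in $\cc\pp^3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper studies holomorphic discs in $X=\cc\pp^3$ with boundary on a Lagrangian rational homology sphere $L$. Two such Lagrangians are familiar: $\rr\pp^3$, and the Chiang Lagrangian $L_\triangle$ \cite{Chi}, a quotient of $S^3$ by a group of order twelve. We make no assumption of symmetry on $L$.

When a Lagrangian has so little rational cohomology, its disc counts can be corrected to give invariants. This is done by Fukaya \cite{Fuk}, Welschinger \cite{Wel}, Solomon and Tukachinsky \cite{ST1} and Hirschi and Hugtenburg \cite{HH}, and equivariantly for $\rr\pp^{2m}$ by Netser Zernik \cite{Z1,Z2}. The open WDVV equations reduce such invariants to a few initial values, which have been found in highly symmetric examples \cite{ST2,HKSSS,Kos}. We ask which initial values can occur at all.

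Fix an orientation and a spin structure on $L$, and let $G=H_1(L;\zz)$. Let $n_g$ be the signed number of Maslov index two discs with boundary class $g\in G$ through a generic point of $L$. Since $L$ is monotone, $n_g$ is invariant under Hamiltonian isotopy. For a character $\chi$ of $G$ we set
\[
W(\chi)=\sum_{g\in G}n_g\,\chi(g),\qquad m_0=W(1).
\]
We have $m_0=0$ for $\rr\pp^3$, and $m_0=\pm3$ for $L_\triangle$ by Evans and Lekili \cite{EL}. Our main result says that there are no other possibilities.

\begin{thm}\label{thm:main}
Let $L\subset\cc\pp^3$ be a Lagrangian rational homology sphere, with any spin structure.

(a) $m_0\in\{0,\pm3\}$.

(b) $H_1(L;\zz)$ is annihilated by $480\,(256-m_0^4)$. In particular, only finitely many lens spaces admit a Lagrangian embedding in $\cc\pp^3$.
\end{thm}

Seidel \cite{Sei} proved that $H^1(L;\zz/8)\neq0$. If the minimal Maslov number is four, then $L$ is homotopy equivalent to $\rr\pp^3$, see \cite{BC1,KS}. When it is two, we know of no earlier bound on $m_0$ or on $H_1(L;\zz)$. The obstruction we find is arithmetic, and the rest of the introduction describes it.

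\subsection{Equivariant invariants and a congruence.}

Discs in $X$ lift to discs in $\cc^4$. A rank two torus acts on the lifts, by scaling the target and rotating the domain, whether or not $L$ has symmetries. In Section \ref{sec:inv} we use this action to define numbers $I_d(Q)$, where $2d$ is the Maslov index and $Q$ is a polynomial in the hyperplane class $H$. Each disc is weighted by the value of $\chi$ on its boundary. All these numbers are determined by
\[
\lambda=\pm W(\chi),\qquad B=I_1(H^2),\qquad A=I_2(H^3),
\]
where the sign is a universal one, fixed in Proposition \ref{prop:summary}. Roughly, $B$ counts Maslov index two discs meeting a line, and $A$ counts Maslov index four discs through a point of $X$.

We write $\zz[\chi]$ for the ring generated by the values of $\chi$, and $(a)_e=a(a+1)\cdots(a+e-1)$. Elements of $\zz[\chi]\otimes\zz_{(p)}$ are called $p$-integral.

\begin{thm}\label{thm:rel}
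(a) There is $\kappa\in\zz[\chi][1/|G|]$ such that
\begin{equation}\label{eq:wdvv}
256-\lambda^4=16\,\kappa\,(8A+\lambda B).
\end{equation}

(b) For every prime $p\geq5$, the numbers $A,B$ are $p$-integral and
\begin{equation}\label{eq:super}
\sum_{\substack{e,n\geq0\\ 4e+n=p-1}}\frac{8nA\,\lambda^{n-1}+(n+1)B\,\lambda^{n}}{n!\,(1-p/4)_e^4}\equiv-p\,B(\chi^p)\pmod{p^2}.
\end{equation}
\end{thm}

Put $c_e=(4e)!/e!^4$. By Wilson's theorem $1/n!\equiv-(4e)!$ in this sum. So modulo any prime above $p$ that does not divide $\lambda$, we get
\begin{equation}\label{eq:modp}
\sum_{0\leq e<p/4}(\alpha e+\beta)\,c_e\,t^{-e}\equiv0,
\end{equation}
with $t=\lambda^4$, $\alpha=8A+\lambda B$ and $\beta=2A$. The left side has the shape of a truncated Ramanujan series for $1/\pi$ \cite{Ram}.

\subsection{Complex multiplication.}

For $\xi\neq0,1$ consider the elliptic curve
\[
E_\xi:\ Y^2=X^3+2X^2+\xi X,\qquad\text{and set}\quad t=\frac{64}{\xi(1-\xi)}.
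\]
We call $t$ \emph{singular} if $E_\xi$ has complex multiplication, and we also call $0$ singular. These are the singular values of a Hauptmodul for the Fricke group $\Gamma_0(2)^+$.

\begin{thm}\label{thm:cm}
For every character $\chi$ of $H_1(L;\zz)$, the number $W(\chi)^4$ is singular.
\end{thm}

The integers with singular fourth power are $0,\pm3,\pm4,\pm12,\pm28,\pm396$. We exclude $\pm4$ by comparing $L$ with the Clifford torus. The last three pairs belong to convergent Ramanujan series, and they fail (\ref{eq:super}) by a sign. The congruences also determine the ratio of $A$ to $B$, which gives the following.

\begin{cor}\label{cor:prop}
Let $\chi=1$. After possibly changing the spin structure, there are $L_0\in\{\rr\pp^3,L_\triangle\}$ and $c\in\qq^\times$ such that $I^L_d=c\,I_d^{L_0}$ for all $d$.
\end{cor}

\begin{rem}
For $L_\triangle$, the computation of \cite{HKSSS} gives $(\lambda,A,B)=(3,1,\frac14)$ up to sign conventions. Then (\ref{eq:modp}) says that $p$ divides $\sum(35e+8)c_e81^{-e}$, a Ramanujan-type congruence (cf. \cite{GZ}). For $p=5$ the left side of (\ref{eq:super}) is $3335/32$, which is indeed $-5/4$ modulo $25$.
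\end{rem}

\begin{rem}
Several ingredients adapt known ideas. Lifting to $\cc^4$ and rotating the domain follows Givental \cite{Giv}. Proposition \ref{prop:summary}(b) is a topological recursion relation of the kind found in \cite{PST}. Equation (\ref{eq:wdvv}) is a case of open WDVV \cite{ST2,HH}; we prove it directly because we need to control denominators. The linking corrections in its proof are those of \cite{Fuk,Wel}. Tonkonog \cite{Ton} relates disc potentials of tori to periods. For the real quintic, disc counts are related to algebraic cycles in \cite{MW} and to Frobenius in \cite{SV}. The Appendix uses the method of Chudnovsky and Chudnovsky \cite{CC}, allowing an exceptional set of primes as in Herblot \cite{Her}.
\end{rem}

\begin{rem}
We do not determine the diffeomorphism type of $L$. The results suggest that $\rr\pp^3$ and $L_\triangle$ may be the only examples.
\end{rem}

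\section{Moduli Spaces of Discs}

\subsection{The pair $(\cc^4,\hl)$ and the torus action.}\label{ss:pair}

Let $\hl\subset S^7\subset\cc^4$ be the preimage of $L$ under the Hopf map. It is Lagrangian. Choose an orthonormal framing of $L$ inducing the spin structure. Together with the Hopf field it frames $\hl$, giving a map $g:\hl\to U(4)$ with $g(tx)=t\,g(x)$ for $t\in S^1$. Put $\theta=\det g$.

A \emph{disc} is a holomorphic map $u:(\dd,\partial\dd)\to(\cc^4,\hl)$, smooth on the closed unit disc $\dd$. Its \emph{degree} $d$ is the winding number of $\theta\circ u|_{\partial\dd}$. Since $H^1(\hl;\rr)=\rr$ and a Hopf circle has degree four, the area of $u$ is $\pi d/4$. Let $M_d$ be the space of parameterized discs of degree $d$. Its expected dimension is $2d+4$. The torus $\tb=S^1\times S^1$ acts by
\[
((t,r)\,u)(z)=t\,u(rz).
\]
We denote the characters $t$ and $r$ by $H$ and $\psi$, so the coefficient $a_j\in\cc^4$ of $z^j$ has weight $H+j\psi$.

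If $u\in M_d$ vanishes at $0$, then $u/z\in M_{d-4}$. So discs of degree $d\leq3$ vanish nowhere, and up to scaling they are exactly the holomorphic discs in $(X,L)$ of Maslov index $2d$.

The \emph{monomial discs} $z^ex$, $x\in\hl$, have infinite stabilizer. Any other disc is of the form $z^av(z^k)$, where $v$ is a non-constant disc and $k$ is maximal. Its stabilizer has order $k$, and
\begin{equation}\label{eq:stab}
d=4a+k\deg v.
\end{equation}

We give $K_d=\bigcup_{k\leq d}M_k$ the topology of locally uniform convergence in the open disc. By Gromov compactness \cite{Fra}, $K_d$ is compact. Bubbles form only at the boundary, and they carry the degree lost in the limit. If no degree is lost, the convergence is smooth on $\dd$.

We orient as in \cite[\S8.1]{FOOO}. Concretely, the linearized problem at $u$ has boundary condition $g(u(z))\rr^4$. Deform the loop $g\circ u$ to $\operatorname{diag}(z^{k_1},\dots,z^{k_4})$ with $k_i\geq0$. The $i$th component of a solution is then
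\begin{equation}\label{eq:model}
\sum_{j=0}^{2k_i}b_jz^j,\qquad b_{2k_i-j}=\overline{b_j}.
\end{equation}
We orient by the real coordinates $b_{k_i}$ and the complex coordinates $b_0,\dots,b_{k_i-1}$. In particular, at regular points $zM_d\subset M_{d+4}$ is the transverse zero locus of $a_0$, as an oriented manifold.

\subsection{Discs of low degree.}

We keep the standard complex structure and perturb $L$, following Oh \cite{Oh}. In this subsection discs are regarded as unparameterized maps to $X$. A \emph{net} is a finite collection of non-constant discs whose boundaries have connected union. It \emph{passes through} the points of this union, and its degree is the sum of the degrees.

\begin{lem}\label{lem:generic}
After a small Hamiltonian isotopy of $L$, all discs of degree one are regular, and the following holds for $k\leq3$ and almost every $(x_1,\dots,x_k)\in L^k$. Every net of degree at most $k$ through $x_1,\dots,x_k$ consists of a single regular disc of degree $k$, which is cut out transversally by the incidence conditions.
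\end{lem}

\begin{proof}
Call a boundary point of a collection \emph{injective} if it is not critical and no other boundary point has the same image. Call a net \emph{good} if each nonempty subcollection has an injective point.

\emph{Step 1.} We show that a net of degree at most three which is not good can be replaced by a net through the same points that has smaller degree, or the same degree and more discs.

We use Lazzarini's theorem \cite{Laz}. A non-constant disc $u$ has finite fibers and finitely many critical points. Moreover $\dd$ is cut by a graph, mapped into $L$, into regions on which $u=v_i\circ\pi_i$. Here $v_i$ is a simple disc, $\pi_i$ is a holomorphic surjection of degree $m_i$ taking boundary to boundary, and $\deg u=\sum m_i\deg v_i$. If a disc of the net is not simple, we replace it by the $v_i$.

So assume all discs are simple, and take a subcollection with no injective point. Away from critical values, the number of boundary points with the same image as $z$ is upper semicontinuous in $z$. It is therefore locally constant on a dense open subset $\Omega$ of the boundary. Near the image of a point of $\Omega$, all the boundary arcs coincide.

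Suppose there are always exactly two arcs, with opposite orientations. Then the sum $T$ of the boundaries is a closed current of finite mass, supported on the image of the complement of $\Omega$. This image is compact and totally disconnected. So $T$ splits into closed currents with disjoint supports of arbitrarily small diameter, which forces $T=0$. The discs then add up to an integral cycle in $X$, and their total degree is a multiple of four. This is impossible.

Hence two arcs have the same image and orientation. By unique continuation the adjacent half-discs have the same image, and by simplicity they belong to different discs. Slit both along the same short path, from the boundary to an interior point not mapped to $L$, and reglue crosswise. We obtain a single disc that is two-to-one near the end of the slit. In its decomposition some $m_i\geq2$, so replacing it by the $v_i$ lowers the degree.

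\emph{Step 2.} Consider good nets of $\nu+1\leq3$ discs, joined along a tree at $\nu$ pairs of boundary points, and let $L$ vary by Hamiltonian isotopy. An element of the cokernel of the universal linearized problem consists of a $T^*X$-valued meromorphic one-form $\eta$ on each disc $v$. It is real on $TL$ along the boundary, with at most simple poles at the nodes.

The quadratic differential $\eta(dv)$ is real along the boundary and has at most two poles, both simple, so it vanishes. Thus $\eta$ annihilates the tangent to the boundary. Near an injective point, pairing with Hamiltonians that vanish on the boundary arc shows that $\eta$ annihilates the normal directions in $L$ as well. So $\eta=0$ on that disc. Removing the disc and repeating, we find that the cokernel is zero.

By the Sard-Smale theorem, for generic $L$ these nets, with degree $d$ and $k$ marked boundary points, form a manifold of dimension $2d+k-\nu$. For $d\leq k$ this is less than $3k$ unless $d=k$ and $\nu=0$. Sard's theorem and Step 1 now give the second assertion. By Step 1 a disc of degree one is good, hence regular.
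\end{proof}

From now on $L$ is in this position.

\subsection{Adding poles.}\label{ss:poles}

Discs of higher degree need not be regular. We embed them in larger spaces that are. Let $z^{-N}K_{d+4N}\supset K_d$ be the compact space of meromorphic discs $w=\sum_{j\geq-N}a_jz^j$ of degree at most $d$.

\begin{lem}\label{lem:poles}
Given $d$, for all large $N$ there is a $\tb$-invariant open neighborhood $U=\bigcup_{0\leq k\leq d}U_k$ of $K_d$ in $z^{-N}K_{d+4N}$, with $U_k$ its part of degree $k$, such that $z^Nw$ is regular for all $w\in U$. Evaluation at any two distinct boundary points is a submersion $U_k\to\hl\times\hl$.
\end{lem}

\begin{proof}
Suppose regularity or submersivity fails at $w$. By duality there is a nonzero one-form with values in $(\cc^4)^*$, real on $z^Ng(w)\rr^4$ along the boundary, and holomorphic except for simple poles at the two points. Clearing the poles and multiplying by $z^N$, we obtain a nonzero holomorphic row vector $\eta$ that vanishes to order $N$ at $0$, with $\eta\,g(w)$ real on $\partial\dd$. In polar coordinates, the last condition gives
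\[
\big|\partial_r|\eta|^2\big|=2\,|\operatorname{Im}\langle\partial_\varphi\eta,\eta\rangle|\leq2\,|\eta|^2\,|\partial_\varphi g(w)|\quad\text{on }\partial\dd.
\]
Integrating $\Delta\log(|\eta|^2+\epsilon)\geq0$ and letting $\epsilon\to0$, we get $N\leq C\cdot\operatorname{length}(w|_{\partial\dd})$, where $C$ depends only on $L$.

Boundary length is continuous under Gromov convergence, by exponential decay along necks. So it is bounded by some $\ell$ on nodal discs of degree at most $d$. If $w_n\to v\in K_d$, the bubbles of $z^Nw_n$ have total degree at most $d-\deg v$. Hence $\limsup\operatorname{length}(w_n|_{\partial\dd})\leq\ell$, whatever the value of $N$. It suffices to take $N>C(\ell+1)$.
\end{proof}

Thus $U_k$ is an oriented manifold of dimension $2k+4+8N$. The subset $K_d\subset U$ is defined by the $4N$ \emph{polar equations} $a_{-N}=\dots=a_{-1}=0$.

\subsection{Bubbling.}\label{ss:bubbling}

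For $w\in U_k$ write $\theta(w(e^{i\varphi}))=e^{i(k\varphi+h(\varphi))}$ with $h$ periodic, and define the \emph{phase}
\[
\Theta(w)=\exp\Big(\frac{i}{2\pi}\int_0^{2\pi}h\,d\varphi\Big)\in S^1.
\]
It has weight $4H+k\psi$. Along a Gromov convergent sequence the functions $h$ have bounded oscillation, and they converge away from the bubbling points. By dominated convergence, $\Theta$ extends continuously to the Gromov compactification. If the main component is $w$ and bubbles of degree $j_i$ are attached at $\zeta_i\in\partial\dd$, its value is
\begin{equation}\label{eq:phase}
\Theta(w)\prod_i(-\zeta_i)^{-j_i}.
\end{equation}

We use the standard gluing theorem \cite{FOOO,BC1} only in the following case: a single regular bubble is attached to $w\in U_k$, and all incidence conditions are transverse. Near such a point the Gromov compactification is a topological manifold with boundary. The boundary orientation differs from the fiber product orientation by a sign that depends only on the placement of the marked points \cite[\S8.3]{FOOO}. In particular it does not depend on the degrees.

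Our relations all come from the following fact. Take an oriented topological manifold or orbifold with boundary, and a continuous system of equations of expected dimension one with compact zero set. Then the signed, weighted number of zeros on the boundary is zero.

\section{Equivariant Invariants and the Congruence}\label{sec:inv}

\subsection{Definition and an overview.}

A \emph{constraint} in degree $d$ is a tuple $f=(f_0,\dots,f_d)$ of continuous functions $U\to\cc$, each with a weight and smooth on every $U_k$, which has no common zero among the monomial discs in $K_d$. Its zero set $Z\subset K_d$ is compact. By (\ref{eq:stab}), the stabilizers on $Z$ have order at most $d$. Let $m$ be a common multiple of these orders.

At $w\in Z$, the weights of the nonzero coefficients of $w$ generate a lattice containing $mH$ and $m\psi$. So for any weight divisible by $m$, some monomial of that weight in the coefficients and their conjugates is nonzero at $w$. Raise the polar equations and the $f_i$ to the power $m$, and add small generic combinations of finitely many such monomials. Near $Z$ the resulting system is transverse on each $U_k$. Its zero set there is $\tb$-invariant of dimension $2-2(d-k)$. It is therefore empty for $k<d$, and a finite union of orbits for $k=d$. We put
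\[
\#(f)=m^{-(4N+d+1)}\sum_{\text{orbits }\tb w}\pm\frac{\chi(\partial w)}{|\operatorname{Stab}w|}.
\]

A generic homotopy also misses $U_k$ for $k<d$, so $\#(f)$ is invariant under homotopies of constraints. If some $f_i$ is a product, $\#(f)$ is the sum of the counts for its factors. It follows that $\#(f)$ does not depend on $m$. By the last sentence of \S\ref{ss:pair} it does not depend on $N$. Since the perturbations span all directions, the solutions of a generic zero-dimensional problem avoid any prescribed null set. We will use this freely.

Choose coordinates $x^0,\dots,x^3$ with $[1:0:0:0]\notin L$. Fix a smooth $\sigma:\cc^4\to\cc$ with $\sigma(tx)=t^4\sigma(x)$ for $t\in S^1$, equal to $\theta$ on $\hl$ and to $(x^0)^4$ near the $x^0$-axis. The equation $\sigma(a_e)=0$ has weight $4(H+e\psi)$ and excludes the discs $z^ex$.

\begin{defn}
Let $f$ be a constraint that includes $\sigma(a_e)$ for all $0\leq e\leq d/4$, and let $Q$ be the product of its weights. We set $I_d(Q)=\#(f)$.
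\end{defn}

Any two choices of the remaining functions are linearly homotopic. So $\#(f)$ depends only on their weights, and it is symmetric and multilinear in them. We now set $\psi=1$. Then $I_d$ is a linear functional on the \emph{$d$-admissible} polynomials $Q(H)$: those of degree at most $d+1$ that are divisible by $\prod_{0\leq e\leq d/4}(H+e)$. We have $I_0=0$, and we put $I_{-1}=0$.

The next proposition collects the properties we need.

\begin{prop}\label{prop:summary}
(a) If $H^4Q(H)$ is $d$-admissible, then $I_d(H^4Q(H))=I_{d-4}(Q(H-1))$.

(b) If $Q$ is $d$-admissible of degree at most $d$, then
\[
I_d((4H+d)\,Q)=\lambda\,I_{d-1}(Q),
\]
where $\lambda=\pm W(\chi)$ with a universal sign.

(c) Let $p\geq5$ be prime, and let $Q$ be $d$-admissible with $p$-integral coefficients. If $d<p$, then $I_d(Q)$ is $p$-integral. If $d=p$ and $Q=H^2R(H)$, then
\[
p\,I_p(Q)\equiv-R(0)\,B(\chi^p)\pmod p.
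\]
\end{prop}

The $d$-admissible polynomials are spanned by the products $(4H+d)Q$ in (b) together with $\prod_{j=0}^d(H+\lfloor j/4\rfloor)$. By (a), $I_d$ takes the value $B,A,0,0$ on the latter for $d\equiv1,2,3,4$ modulo $4$. So for fixed $\lambda$, every $I_d(Q)$ is a universal linear combination of $A$ and $B$.

\subsection{Proof of Proposition \ref{prop:summary}.}

(a) Represent $4H^4$ by $\sigma(a_0),a_0^1,a_0^2,a_0^3$. Where the last three vanish, the first is $(a_0^0)^4$. So $H^4$ is represented by $a_0=0$, which is one more block of polar equations for $w/z$. The coefficient $a_j$ of $w$ is the coefficient $a_{j-1}$ of $w/z$, and this replaces $H$ by $H-\psi$.

(b) By linearity, assume $Q$ is a product of $d$ weights including those of the $\sigma(a_e)$. Let $F=0$ be the corresponding perturbed system. It has no zeros in degree below $d-1$, and in degree $d-1$ its zeros are the orbits that compute $I_{d-1}(Q)$. Choose a generic function $f$ of weight $m(4H+d\psi)$, nonzero on these orbits. On the Gromov compactification of $U_d$, modulo $\tb$, consider
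\[
F=0,\qquad f=\tau\,\Theta^m,\qquad\tau\in[0,\infty).
\]
Here $F$ and $f$ are evaluated on the main component. The zero set is compact, of expected dimension one. Up to a common normalization, the face $\tau=0$ contributes $m\,I_d((4H+d)Q)$.

At any other boundary zero, the main component $w$ lies on one of the orbits above, and a single bubble of degree one is attached at some $\zeta$. By (\ref{eq:phase}), the equation for $f$ has $m$ solutions $\zeta$, all with the same sign. For each of them $w(\zeta)$ is a generic point, so the bubbles are transverse and their weighted number is $W(\chi)$. This face contributes $\pm m\,W(\chi)\,I_{d-1}(Q)$.

(c) For $d<p$ take $m=d!$. For $d=p$, equation (\ref{eq:stab}) shows that the only discs with stabilizer of finite order divisible by $p$ are $v(z^p)$, $v\in M_1$. Their stabilizer is the group $\mu_p$ of rotations.

Since $M_1/\tb$ has dimension four, a small perturbation of $\sigma(a_0)$ and two generic linear forms in $a_0$ have no common zero on it. So if $H^3$ divides $Q$ we may take $m=(p-1)!$, and $I_p(Q)$ is $p$-integral. It remains to prove the congruence for one $R$ with $R(0)$ prime to $p$.

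Take the constraint consisting of $\sigma(a_0)$, a linear form $l(a_0)$, the $\sigma(a_e)$ for $1\leq e\leq p/4$, and functions of weight $j\psi$ for $0<j<p$, $4\nmid j$. The product of its weights is $4H^2R$, with $R(0)=(p-1)!\equiv-1$. The last $p-1$ functions have $\mu_p$-weights $1,\dots,p-1$, each occurring once.

Take $N$ divisible by $p$. The fixed locus of $\mu_p$ in $U_p$ consists of discs $v(z^p)$, where $v$ has degree one and a pole of order at most $N/p$. The $\mu_p$-invariant equations are the polar equations of $v$ and $\sigma(a_0)=l(a_0)=0$. We may assume they cut out finitely many orbits of the fixed locus transversally. The signed number of these, with weights $\chi(\partial v)^p$, is $4B(\chi^p)$. The other equations vanish on the fixed locus.

We compute the oriented normal representation of the fixed locus by deforming $g\circ v$ to $\operatorname{diag}(z,1,1,1)$, with $N$ so large that the operators remain surjective. In the model (\ref{eq:model}) with $k_1=p$, the normal coordinates are $b_1,\dots,b_{p-1}$ and the polar coefficients $a_j$ with $p\nmid j$. They carry the complex orientation. This is precisely the oriented representation in which the non-invariant equations take values. So we can perturb these equations near the fixed orbits to make each orbit a transverse zero, with the same sign as in the fixed locus.

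These orbits contribute $4B(\chi^p)/p$. Away from them we may use $m=(p-1)!$, so the remaining contribution is $p$-integral. \qed

\subsection{Proof of Theorem \ref{thm:rel}(b).}

The integrality of $A$ and $B$ is contained in Proposition \ref{prop:summary}(c). For the congruence we rewrite that proposition in terms of series. Let $D=q\,\frac{d}{dq}$ and $\phi=\sum_eq^{4e}/e!^4$, so $D^4\phi=256q^4\phi$. For $\deg Q\leq d+1$ put
\[
[Q]_d=q^{-d}\,Q(-D/4)\,\phi=\sum_{e\geq0}Q(-e)\frac{q^{4e-d}}{e!^4}.
\]
The series $[Q]_d$ determines $Q$, and it lies in $q\,\cc[[q]]$ exactly when $Q$ is $d$-admissible. Also $[H^4Q(H)]_d=[Q(H-1)]_{d-4}$, and different residues of $d$ modulo $4$ involve different powers of $q$. By part (a), the rule $I([Q]_d)=I_d(Q)$ therefore defines a linear functional on those sums of such series that lie in $q\,\cc[[q]]$. We have
\begin{equation}\label{eq:values}
I(q^{-2}D^3\phi)=-64A,\qquad I(q^{-1}D^2\phi)=16B,\qquad I(D\phi)=I(q\phi)=0.
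\end{equation}
Part (b) says that $I((D+\lambda q)F)=0$ whenever $F\in q\,\cc[[q]]$ is a sum of series $[Q]_d$ with $\deg Q\leq d$.

We work modulo $\epsilon^2$. Put $D_\epsilon=D+4\epsilon$ and
\[
u_i=e^{-\lambda q}D_\epsilon^i\sum_{e\geq0}\frac{q^{4e}}{(1+\epsilon)_e^4}=\sum_ku_{i,k}\,q^k.
\]
Then $(D_\epsilon+\lambda q)u_i=u_{i+1}$ and $u_4=256q^4u_0$. Hence $\sum_{i=0}^3(-1)^iu_iD^{3-i}\phi$ is annihilated by $D_\epsilon+\lambda q$. Its constant term is zero, so it vanishes. It follows that the truncation
\[
F=q^{-p}\sum_{i=0}^3(-1)^i\Big(\sum_{k\leq p-3+i}u_{i,k}\,q^k\Big)D^{3-i}\phi
\]
lies in $q\,\cc[[q]]$, since the discarded tails do. It is a sum of series $[Q]_d$ with $\deg Q\leq d$. Using $u_{i+1,k}=(k+4\epsilon)u_{i,k}+\lambda u_{i,k-1}$ we find
\[
(D+\lambda q+p+4\epsilon)F=\sum_{i=0}^3(-1)^{i+1}(p-2+i+4\epsilon)\,u_{i,p-2+i}\,q^{i-2}D^{3-i}\phi.
\]
Applying $I$ and (\ref{eq:values}), we obtain
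\begin{equation}\label{eq:G}
(p+4\epsilon)\,I(F)=64(p-2+4\epsilon)\,u_{0,p-2}\,A+16(p-1+4\epsilon)\,u_{1,p-1}\,B.
\end{equation}

The coefficients $u_{i,k}$ occurring in $F$ are $p$-integral, because the only term containing $1/p!$ is a multiple of $\epsilon^3$. So $F=\sum_{d=p-3}^p[Q_d]_d$, with $Q_d$ admissible and $p$-integral. The terms with $k=0$ give $Q_p\equiv-64H^3-64\epsilon H^2$ modulo $H^4$. Write $I(F)=j_0+\epsilon j_1$. By part (c), $p\,j_1\equiv64B(\chi^p)$ modulo $p$.

The right side of (\ref{eq:G}) is the first order expansion of a rational function $\Gamma(\epsilon)$ with $p$-integral Taylor coefficients. Therefore
\[
\Gamma(-p/4)\equiv p\,j_0-\tfrac p4\,(p\,j_1+4j_0)\equiv-16\,p\,B(\chi^p)\pmod{p^2}.
\]
Finally, with $n=p-1-4e$, which is even,
\[
u_{0,p-2}=-\sum_e\frac{n\lambda^{n-1}}{n!\,(1+\epsilon)_e^4},\qquad u_{1,p-1}=\sum_e\frac{4(e+\epsilon)\lambda^n}{n!\,(1+\epsilon)_e^4}.
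\]
So $\Gamma(-p/4)$ is $16$ times the left side of (\ref{eq:super}). \qed

\section{Boundary Constraints}

The congruences are empty if $A=B=0$. In this section we control that possibility, using discs through a point of $L$.

\subsection{Proof of Theorem \ref{thm:rel}(a).}\label{ss:wdvv}

Take $U$ as in Lemma \ref{lem:poles} for degree five. Let $V_k$ be the quotient of $U_k$ by scaling only, and regard $w(1)$ as a point of $L$. We always impose the perturbed polar equations, and count dimensions after doing so. Thus $V_k$ has dimension $2k+3$.

For generic $x\in L$, let $C_x$ be the $1$-cycle formed by the boundaries of the degree one discs through $x$, with their signs and weights. It bounds a smooth chain $S$ with coefficients in $\zz[\chi][1/|G|]$, which we take in general position. Consider the chain
\[
\yy_d=\{w\in V_d:w(1)=x\}+\{w\in V_{d-1}:w(1)\in S\},
\]
of dimension $2d$, with weights $\chi(\partial w)$. The first summand has a face where the point $1$ lies on a bubble of degree one. We orient the second summand so that its face $w(1)\in\partial S$ cancels this one.

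For generic $y\in L$, let $\kappa(y)$ be the weighted number of degree two discs through $x$ and $y$, plus the intersection number of $C_y$ with $S$. The signs are those induced when these discs are bubbles at the point $1$ in the boundary of $\yy_d$. By Lemma \ref{lem:generic}, $\kappa(y)$ is defined for almost all $y$, and it lies in $\zz[\chi][1/|G|]$.

Let $m=12$, and let $f_1,\dots,f_4$ be perturbations of $\sigma(a_0)^m$ and $(a_0^i)^{4m}$, $i=1,2,3$. We first perturb these and the polar equations $\tb$-equivariantly, as in Section \ref{sec:inv}. We then make a much smaller generic perturbation that is equivariant only under scaling, which acts freely.

Let $Y_d$ be the number of solutions of $f_1=\dots=f_d=0$ on $\yy_d$, divided by $m^{4N}(4m)^d$. We fix the overall orientation so that $Y_0=1$. For $d=4$ the unperturbed equations say that $a_0=0$. Division by $z$ then gives $Y_4=Y_0=1$.

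For $1\leq d\leq4$, consider on the Gromov compactification of $\yy_d$ the system
\[
f_1=\dots=f_{d-1}=0,\qquad f_d=\tau\,\Theta^m,\qquad\tau\in[0,\infty).
\]
Since $m$ is even, $\Theta^m$ agrees on the two faces that we cancelled. We list the boundary zeros, with a common normalization. The face $\tau=0$ gives $4Y_d$. Otherwise let $j$ be the total degree of the bubbles, adding one if the point $1$ lies on a bubble and maps to $S$.

\emph{No bubble at $1$.} The main component lies in $\yy_{d-j}$ and satisfies $2d-2$ real equations, so $j=1$. As in Proposition \ref{prop:summary}(b), these zeros give $\lambda Y_{d-1}$.

\emph{A bubble at $1$.} The main component lies in $V_{d-j}$, and the first $d-1$ equations leave dimension $5-2j$. So $j\leq2$. Suppose the bubble at $1$ contributes one to $j$. Then $w(1)\in C_x$, which is two more conditions. So $j=1$, and we are on the cancelled face.

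Suppose instead that the bubbles at $1$ contribute two. There are then no other bubbles, and the last equation leaves finitely many main components $w$. For each of them $y=w(1)$ is generic, and the bubbles are those counted by $\kappa(y)$.

We claim that $\kappa(y)$ does not depend on $y$. Given generic $y,y'$, take $d=2$ and replace the system by three generic real equations in $a_0$, invariant under scaling, whose only zeros on $L$ are $y$ and $y'$, with opposite signs. These equations have no solution on $\yy_1$. The only uncancelled boundary zeros have a constant main component, so $\kappa(y)=\kappa(y')$. Write $\kappa$ for this value.

It remains to count the main components $w$. This number is unchanged by the second perturbation, so we use the $\tb$-equivariant equations. The zeros of $f_1,\dots,f_{d-1}$ in $V_{d-2}$ are circles, and their weighted number is $\gamma_{d-2}$, where
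\[
\gamma_{-1}=\gamma_0=0,\qquad\gamma_1=B,\qquad\gamma_2=A.
\]
Along a circle with stabilizer of order $k$, the function $\Theta^m/f_d$ winds $m(d-2)/k$ times. Absorbing a universal sign into $\kappa$, we conclude that
\begin{equation}\label{eq:Y}
4Y_d=\lambda Y_{d-1}+(d-2)\,\kappa\,\gamma_{d-2},\qquad1\leq d\leq4.
\end{equation}
Since $Y_0=Y_4=1$, this gives $256=\lambda^4+16\kappa\lambda B+128\kappa A$. \qed

\subsection{A second boundary point.}

When $\lambda^4=256$ we need the derivative of (\ref{eq:Y}) in the direction of a point constraint.

\begin{lem}\label{lem:second}
If $\chi=1$, $\lambda^4=256$ and $A=B=0$, then $\kappa=0$.
\end{lem}

\begin{proof}
Choose a second generic pair $(x',S')$ like $(x,S)$. We repeat \S\ref{ss:wdvv} over $\qq[s]/(s^2)$. Along with the discs considered there, we count with weight $s$ the discs with one \emph{extra point} $\zeta'$, which ranges over the whole boundary and maps to $x'$ or to $S'$. If it maps to $x'$, we lower the degree of the disc by one and multiply $\Theta$ by $\zeta'$. With these conventions the dimension formulas, the weight of $\Theta$, and (\ref{eq:phase}) for $\Theta^m$ are unchanged. Lemmas \ref{lem:generic} and \ref{lem:poles} provide transversality, now with up to three generic points $x,x',y$.

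The dimension count is the same as before, except that a bubble can now have degree zero. Such a bubble is a disc of $C_{x'}$ carrying the extra point, and attaching it is one real condition. If it does not carry the point $1$, its face cancels the face where the extra point maps to $\partial S'$. If it does, then $1$ maps to $S$, and the face requires $w(1)\in C_{x'}$ with multiplicity $\pm S\cdot C_{x'}$. We add this cycle to the boundaries of the bubbles of degree one through $x$, and bound the sum by a chain $S+sS''$, which replaces $S$.

On every other face the extra point, if present, lies either on the main component or on the bubble. So the proof that $\kappa$ is constant and the proof of (\ref{eq:Y}) go through, and give
\[
4Y_d^s=\lambda^sY^s_{d-1}+(d-2)\,\kappa^s\gamma^s_{d-2},\qquad1\leq d\leq4,
\]
where each quantity reduces to the earlier one at $s=0$.

The coefficient of $s$ in $\lambda^s$ counts discs through a generic point and $x'+S'$. This is $\pm\kappa$, since the count defining $\kappa$ is symmetric in its two points up to sign. The coefficient of $s$ in $\gamma^s_k$ is $\pm Y_{k+1}$, with a sign independent of $k$, as one sees by rotating $\zeta'$ to $1$. By (\ref{eq:Y}), $Y_k=(\lambda/4)^k$. No disc of degree at most one passes through both $x$ and $x'$, and $x\notin S'$, $x'\notin S$. So $Y_0^s=1$, and $Y_4^s=1$ by division by $z$.

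Write $Y_d^s=(\lambda/4)^d(1+s\,y_d)$. We find
\[
\lambda\,(y_d-y_{d-1})=\pm\kappa\pm(d-2)\kappa,\qquad y_0=y_4=0,
\]
with signs independent of $d$. Summing over $d$ gives $(\pm4\pm2)\kappa=0$.
\end{proof}

\section{Proofs of the Main Results}

\subsection{Singular values.}

\begin{proof}[Proof of Theorem \ref{thm:cm}]
Let $t=\lambda^4$. The values $0$ and $256$ are singular; for the latter, $j(E_{1/2})=8000$. Otherwise $\alpha=8A+\lambda B$ is nonzero by (\ref{eq:wdvv}), and (\ref{eq:modp}) holds at almost all primes. Proposition \ref{prop:cm} in the Appendix shows that $t$ is singular.
\end{proof}

The curves $E_\xi$ and $E_{1-\xi}$ are $2$-isogenous, and their invariants satisfy
\[
j+j'=t^2-207t+3456,\qquad jj'=(t+144)^3.
\]
So a rational singular value comes from orders of class number at most two. From the known list of these orders, the rational singular values are
\begin{gather*}
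0,\ 3^4,\ 4^4,\ 12^4,\ 28^4,\ 396^4,\ 648,\ 2304,\ 2509056,\\
-144,\ -1024,\ -3969,\ -12288,\ -82944,\ -6635520,\ -199148544.
\end{gather*}
Hence
\begin{equation}\label{eq:list}
|m_0|\in\{0,3,4,12,28,396\}.
\end{equation}

\begin{lem}\label{lem:480}
The class $\omega=\sum n_g\,g\in G$ satisfies $480\,\omega=0$.
\end{lem}

\begin{proof}
A singular value lies in a ring class field. Such a field is generalized dihedral over $\qq$ \cite{Cox}, so its abelian subfields have Galois group of exponent two. Let $\rho$ be an automorphism of a cyclotomic field containing $i$ and the values of $\chi$. By Theorem \ref{thm:cm}, $\rho^2$ fixes $W(\chi)^4$, and it also fixes $i$. So $\rho^8$ fixes $W(\chi)$.

Thus $W(\chi^{a^8})=W(\chi)$ for all $\chi$ and all $a$ prime to $|G|$. By Fourier inversion $n_{a^8g}=n_g$, so $(a^8-1)\omega=0$. Every unit modulo the order of $\omega$ therefore has order dividing $8$. This forces the order of $\omega$ to divide $2^5\cdot3\cdot5$.
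\end{proof}

\subsection{Floer homology.}

From now on $\chi=1$. We use the pearl complex of Biran and Cornea \cite{BC1,BC2}, over $\zz$ and graded by $\zz/2$. Its homology $HF(L)$ is an algebra over $QH(X)=\zz[H]/(H^4-1)$, and $c_1=4H$ acts by $m_0$ (see \cite[\S6]{Aur}, \cite[\S2]{She}). The last fact holds over $\zz$ because $L$ is oriented, so that half the Maslov class is an integral lift of $c_1$ to $H^2(X,L)$.

\begin{lem}\label{lem:floer}
(a) $G$ is annihilated by $480\,(256-m_0^4)$.

(b) If $\kappa=0$, then $HF(L)\otimes\qq$ has dimension two.
\end{lem}

\begin{proof}
Take a Morse function with one minimum $x$ and one maximum $y$. The differential is $\delta=\partial+\partial_1+\partial_2$, where $\partial_j$ raises the Morse index by $2j-1$. The map $\partial:C_2\to C_1$ is injective with cokernel $G$, and $\partial_1x$ represents $\pm\omega$. Over $\qq$, the odd part of the complex is spanned by $\delta C_2$ and the cycle $y$, so $\delta$ vanishes on it. Hence $HF_{\mathrm{odd}}(L)=C_{\mathrm{odd}}/\delta C_{\mathrm{even}}$, which surjects onto $G/\langle\omega\rangle$. This group is annihilated by $c_1^4-m_0^4=256-m_0^4$. With Lemma \ref{lem:480} we get (a).

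For (b), choose $c\in C_2\otimes\qq$ with $\partial c=-\partial_1x$. Then $\delta(x+c)=\partial_2x+\partial_1c$ is a multiple of $y$. The coefficient counts degree two discs through $x$ and $y$, flow lines from $C_x$ to $C_y$, and intersections of $C_y$ with the unstable cells of $c$. The flow lines leaving $C_x$, together with these cells, form a chain bounding $C_x$. So the coefficient is $\pm\kappa$. (In both counts, the relative sign is the one that cancels the jump as $C_y$ crosses $C_x$.) If $\kappa=0$, the classes of $x+c$ and $y$ form a basis.
\end{proof}

\subsection{Excluding $\pm4$.}

Suppose $m_0=\pm4$. If $\kappa\neq0$, then $\alpha=0$ by (\ref{eq:wdvv}), and then $\beta=0$ by Proposition \ref{prop:cm}(a). So $A=B=0$, contradicting Lemma \ref{lem:second}. Hence $\kappa=0$, and $HF(L)\otimes\cc$ has dimension two.

Let $T$ be the Clifford torus, with the $\pm1$-valued local system for which its disc count is $m_0$. This is the critical point $\pm(1,1,1)$ of the potential $z_1+z_2+z_3+(z_1z_2z_3)^{-1}$, where the Hessian is definite. By Cho \cite{Cho}, $\mathcal{C}=HF(T,T;\rr)$ is the Clifford algebra of a definite form of rank three. Its even part is the algebra of quaternions.

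The generalized $m_0$-eigenspace of $c_1$ is one-dimensional. So by \cite[Corollary 2.19]{She}, $T$ split-generates the corresponding summand of the monotone Fukaya category over $\cc$. Put $M=HF(T,L;\rr)$. Since $\mathcal{C}$ is semisimple, $HF(L)\otimes\cc$ is the graded endomorphism algebra of the $\mathcal{C}\otimes\cc$-module $M\otimes\cc$.

The irreducible graded module has dimension $(2|2)$, and its endomorphism algebra has dimension two. So $M\otimes\cc$ is irreducible. The even part of $M$ is then a module over the quaternions of real dimension two, which is impossible.

\subsection{Excluding $\pm12$, $\pm28$ and $\pm396$.}

Both parts of Theorem \ref{thm:rel} are preserved by $(\lambda,B)\mapsto(-\lambda,-B)$, so we may assume $\lambda>0$. For $\lambda=12,28,396$, Ramanujan's series \cite{Ram} is $\sum(\alpha e+\beta)c_e\lambda^{-4e}$, with
\[
(\alpha,\beta)=(10,1),\quad(40,3),\quad(26390,1103).
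\]
By \cite[Theorem 1]{CDLNS}, the sum of its first $p$ terms is $\pm\beta p$ modulo $p^2$ for all large $p$. As $p$ divides $c_e$ for $p/4<e<p$, these pairs satisfy (\ref{eq:modp}). By Proposition \ref{prop:cm}(a) they are proportional to $(8A+\lambda B,2A)$. Thus $(A,B)=c\,(A_0,B_0)$ with $c\in\qq$ and $(A_0,B_0)$ as in the table below.

The prime $p$ in the table does not divide $480\lambda(256-\lambda^4)$. By Lemma \ref{lem:floer}(a) it does not divide $|G|$, so $\kappa$ is $p$-integral. So are $A$ and $B$, and (\ref{eq:wdvv}) shows that $c$ is a $p$-adic unit. Hence $(A_0,B_0)$ satisfies (\ref{eq:super}). Dividing by $\lambda^{p-2}/(p-1)!\equiv-1/\lambda$, we obtain
\[
\sum_{4e+n=p-1}\big(8nA_0+(n+1)\lambda B_0\big)\,r_e\equiv p\lambda B_0\pmod{p^2},
\]
where $r_0=1$ and $r_{e+1}/r_e=256\,n(n-1)(n-2)/\big(\lambda^4(n-3)^3\big)$. The sums have two, three and six terms. Evaluating both sides modulo $p^2$ gives
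\[
\begin{array}{c|c|c|c|c|c}
\lambda&\lambda^4-256&(A_0,B_0)&p&\text{left side}&\text{right side}\\\hline
12&2^{12}\cdot5&(1,1)&7&14&-14\\
28&2^{13}\cdot3\cdot5^2&(3,2)&11&-11&11\\
396&2^{12}\cdot5^2\cdot7^2\cdot13^2\cdot29&(1103,111)&23&-69&69
\end{array}
\]
Each row is a contradiction. Together with (\ref{eq:list}) this proves Theorem \ref{thm:main}(a), and part (b) is Lemma \ref{lem:floer}(a). \qed

\begin{proof}[Proof of Corollary \ref{cor:prop}]
The degree modulo two is a class in $H^1(L;\zz/2)$. Changing the spin structure by it reverses the sign of $\lambda$, so we may assume that $L$ has the same $\lambda$ as $L_0=\rr\pp^3$ or $L_0=L_\triangle$. By (\ref{eq:wdvv}), the pairs $(A,B)$ of $L$ and $L_0$ are nonzero. It suffices to show that they are proportional. If $\lambda=0$, then (\ref{eq:super}) gives $p\mid B$ for all $p\equiv1$ modulo $4$, so $B=0$. If $\lambda=\pm3$, apply Proposition \ref{prop:cm}(a).
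\end{proof}

\section{Appendix: A Criterion for Complex Multiplication}

This appendix is purely arithmetic.

\begin{prop}\label{prop:cm}
Let $\xi\neq0,1$ be algebraic and let $t=64/(\xi(1-\xi))$. Let $\mathcal V$ be the space of pairs of algebraic numbers $(\alpha,\beta)$ that satisfy (\ref{eq:modp}) at all but finitely many primes.

(a) $(0,1)\notin\mathcal V$. In particular, $\dim\mathcal V\leq1$.

(b) If $\mathcal V\neq0$, then $E_\xi$ has complex multiplication.
\end{prop}

We need two lemmas. In both, $E:Y^2=f(X)$ is an elliptic curve over a number field $K$, Galois over $\qq$, and $f$ is a monic cubic.

\begin{lem}\label{lem:density}
If $E$ has no complex multiplication, then the rational primes lying below a supersingular prime of $E$ have density zero.
\end{lem}

\begin{proof}
Let $\mathcal G$ be the image of $\operatorname{Gal}(\overline\qq/\qq)$ acting on the $\ell$-adic Tate module $\bigoplus_\rho V_\rho$ of the Weil restriction of $E$, where $V_\rho=V_\ell(E^\rho)$. Let $n=12[K:\qq]$. At a supersingular prime, the ratio of the Frobenius eigenvalues is a twelfth root of unity. So for the primes in question, Frobenius lies in the set of $\gamma\in\mathcal G$ such that $\gamma^n$ has equal eigenvalues on some $V_\rho$. This set is $\ell$-adic analytic. By Chebotarev's theorem it is enough to show that it has empty interior.

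If not, then for one $\rho$ the condition holds near some Frobenius element $\gamma$, which is semisimple. The Lie algebra of $\mathcal G$ is reductive, and by Serre's open image theorem \cite{Ser} its derived algebra $\mathfrak s$ maps onto each $\mathfrak{sl}(V_\rho)$. So $\mathfrak s$ is a product of copies of $\mathfrak{sl}_2$, which $\operatorname{Ad}\gamma$ permutes.

Take the factor that acts on $V_\rho$. The first power of $\operatorname{Ad}\gamma$ preserving it is a semisimple automorphism of $\mathfrak{sl}_2$, so it fixes a nonzero semisimple element. Summing over the orbit of that element gives $v\in\mathfrak s$ that commutes with $\gamma$ and has distinct eigenvalues on $V_\rho$. Then $(\gamma\exp\epsilon v)^n=\gamma^n\exp(n\epsilon v)$ has distinct eigenvalues on $V_\rho$ for small $\epsilon\neq0$, a contradiction.
\end{proof}

\begin{lem}\label{lem:exact}
Let $c\in K$ and $\eta=(X+c)\,dX/Y$. There is no density zero set $\mathcal P$ of rational primes such that $\eta$ is exact modulo every prime of $K$ not lying above $\mathcal P$.
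\end{lem}

\begin{proof}
Suppose there is, and enlarge $\mathcal P$ by finitely many primes as needed. Let $T$ be a local parameter at infinity, a multiple of $X/Y$, scaled so that fixed multiples of $X$ and of $\eta/dT$ have expansions with coefficients in $\mathcal O_K$. Replace $X$ and $\eta$ by these multiples. Write $\eta=\sum b_nT^{n-1}dT$, where $b_0=0$, and put $Z=\sum b_nT^n/n$. The form $\eta$ has a single double pole, so it is not exact in characteristic zero. Hence $X$ and $Z$ are algebraically independent.

For $p\notin\mathcal P$, exactness gives $p\mid b_{pk}$ for all $k$. So the exponent of $p$ in the denominator of $b_n/n$ is at most $n/p^2$. For $p\in\mathcal P$ it is at most $n/p$. Therefore the coefficient of $T^n$ in any monomial in $T$, $T^2X$ and $TZ$ has denominator dividing
\[
\delta_n=\prod_{p\notin\mathcal P}p^{\lfloor n/p^2\rfloor}\prod_{p\in\mathcal P}p^{\lfloor n/p\rfloor}.
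\]
Since $\mathcal P$ has density zero, $\log\delta_n=o(n\log n)$.

Let $k$ be large. By Siegel's lemma there is a nonzero polynomial $P$ over $\mathcal O_K$, of degree at most $k$ in each of two variables and of logarithmic height $o(k^2\log k)$, such that
\[
T^{3k}P(X,Z)=\gamma\,T^n+\cdots,\qquad\gamma\neq0,\quad n\geq k^2/2.
\]
Fix a complex embedding of $K$, and uniformize $E$ by a variable $z$. Then $X$ and $Z$ are linear combinations of $1$, $z$ and the Weierstrass functions $\wp(z)$, $\zeta(z)$. So, with $\sigma$ the Weierstrass sigma function, $\sigma(z)^{3k}P(X,Z)$ is entire. On $|z|=R\geq1$ the logarithm of its modulus is at most $O(kR^2)+o(k^2\log k)$. Cauchy's inequality with $R=n^{1/4}$ gives
\[
\log|\gamma|\leq-\tfrac14\,n\log n+o(n\log n).
\]
This holds for every embedding. For large $k$, the nonzero algebraic integer $\delta_n\gamma$ then has norm less than one in absolute value, which is impossible.
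\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cm}]
Let $f=X^3+2X^2+\xi X$, with $\xi$ a variable for the moment. Let $h(\xi)$ and $h_1(\xi)$ be the coefficients of $X^{p-1}$ and $X^{p-2}$ in $f^{(p-1)/2}$. So $h$ is the Hasse invariant. Expanding the power, we see that modulo $p$ it is $\pm{}_2F_1(\frac14,\frac34;1;\xi)$, truncated to degree less than $p/4$. Clausen's identity reads ${}_2F_1(\frac14,\frac34;1;\xi)^2=\sum c_et^{-e}$. In both series, the terms of index between $p/4$ and $p$ are divisible by $p$. Comparing coefficients of $\xi^n$ for $n<p$ gives
\begin{equation}\label{eq:clausen}
h(\xi)^2\equiv\sum_{0\leq e<p/4}c_e\,t^{-e}\pmod p.
\end{equation}
Every elliptic curve over a number field has infinitely many ordinary primes, by Deuring's criterion or Lemma \ref{lem:density}. This proves (a).

For (b) we may assume $\xi\neq\frac12$. Let $(\alpha,\beta)\in\mathcal V$ be nonzero, so $\alpha\neq0$ by (a). Apply the Cartier operator to the identity
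\[
4\xi(1-\xi)\,\partial_\xi\frac{dX}{Y}=\frac{(X+\xi)\,dX}{Y}-2\,d\Big(\frac{X(X+2-\xi)}{Y}\Big).
\]
We get $4\xi(1-\xi)h'\equiv h_1+\xi h$. Differentiating (\ref{eq:clausen}), we can therefore write (\ref{eq:modp}) as
\[
h\,(h_1+c\,h)\equiv0,\qquad c=\xi+2(1-2\xi)\beta/\alpha.
\]
So $h_1+ch\equiv0$ at almost all ordinary primes. This says that the Cartier operator annihilates $(X+c)\,dX/Y$, that is, the form is exact modulo the prime. If $E_\xi$ had no complex multiplication, Lemmas \ref{lem:density} and \ref{lem:exact} would contradict each other.
\end{proof}

\end{document}
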